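\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Pp}{\mathbb P}
\newcommand{\Ee}{\mathbb E}
\newcommand{\Bb}{\mathbb B}
\newcommand{\Acal}{\mathcal A}
\newcommand{\Ecal}{\mathcal E}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\capa}{cap}
\title{Cluster-cluster aggregation is fractal in dimensions two and three}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
In this paper we prove that diffusion-limited cluster-cluster aggregation (DLCA) produces fractal clusters, as simulations have indicated since 1983. In the zero-density model on $\Z^d$, $d=2,3$, the cluster formed from $n$ particles has diameter at least $n^{1/d+\delta}$ with high probability. This holds for every mobility that is nonincreasing in the mass. On $\Z^2$ with constant mobility the diameter is at least $n^{0.59}$, so the dimension is less than $1.7$. A power improvement is also proved for the planar model at small positive density. The main tool is the electrostatic polarizability of a cluster. We show that it is superadditive on average in every collision, and strictly so when the two clusters are comparable.
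\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

In this paper we study diffusion-limited cluster-cluster aggregation (DLCA), in which every cluster moves as a rigid random walker and clusters stick together when they touch. Any $n$ sites of $\Z^d$ have diameter at least of order $n^{1/d}$. We show that DLCA clusters exceed this bound by a power of $n$ in dimensions two and three. To our knowledge, no such bound was known for a diffusion-limited aggregation model driven by simple random walks on $\Z^d$.

The belief that diffusion builds sparse clusters goes back to the DLA model of Witten and Sander \cite{WS}, where single particles arrive from infinity. Kesten \cite{Kesten} bounded the radius of planar DLA by $O(n^{2/3})$. In the other direction, Dembo and Junge \cite{DJ} recently proved that the edge boundary of DLA has order $n$. As they point out, it is still unknown whether the radius divided by $n^{1/d}$ tends to infinity.

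The same question arises at positive density. Multi-particle DLA (MDLA) grows linearly when the particle density is large enough \cite{SS,Sly}. Procaccia, Wang and Zhang \cite{PWZ} studied a percolative version, in which the aggregate absorbs whole occupied components. In the plane they proved linear growth above intensity $2/3$, and explosion from the percolation threshold on. Both models are conjectured to grow at least linearly at every positive density. The heuristic reason is that a fractal aggregate eventually becomes sparser than the cloud that feeds it.

If the occupied components themselves move rigidly, one obtains DLCA. The model is due to Meakin \cite{Meakin} and to Kolb, Botet and Jullien \cite{KBJ}, and is the standard description of fast aggregation in colloids. At low density, simulations give a dimension of about $1.45$ in the plane \cite{Meakin} and $1.7$--$1.8$ in space \cite{JJE}. The second value agrees with experiments \cite{WO}. Berger, Procaccia, Schmid and Sharon \cite{BPSS} studied existence and blowup for a closely related model on $\Z^d$. The growth rate they conjecture is faster than the one they expect for ball-like clusters, so here too the geometry of the clusters is decisive; see also \cite[Section 1.5]{PWZ}.

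What makes DLCA accessible is that a typical particle takes part in collisions between comparable clusters on a positive fraction of all scales. We find a notion of volume that does not decrease on average in any collision, and that gains a fixed factor in each collision of this kind. DLA and MDLA have no such collisions, and the questions above remain open for them.

\subsection{Model and notation}

Throughout, $d\in\{2,3\}$. A \emph{cluster} is a finite, nonempty, nearest-neighbor connected subset of $\Z^d$. Its \emph{mass} is its cardinality $|A|$. Diameters and balls $\Bb(x,r)$ are Euclidean. For a finite set $K$, let $\omega_K$ be its harmonic measure from infinity for simple random walk. Put
\[
\kappa(K)=1\quad\text{if }d=2,\qquad \kappa(K)=\capa(K)\quad\text{if }d=3,
\]
where $\capa$ is the random walk capacity.

The \emph{contact set} of two clusters is
\[
K(A,B)=A-B+\{0,\pm e_1,\ldots,\pm e_d\}.
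\]
It consists of the $v$ for which $B+v$ meets or is adjacent to $A$. If $B$ arrives from infinity by a random walk, its displacement $v$ at the first contact has law $\omega_{K(A,B)}$. With this $v$, write
\[
A\oplus B=A\cup(B+v).
\]
This is a cluster of mass $|A|+|B|$. Up to translation, its law is symmetric in $A$ and $B$.

A \emph{mobility} is a nonincreasing function $w:\mathbb N\to(0,\infty)$, such as $w(m)=m^{-a}$ with $a\ge0$. \emph{Zero-density DLCA} starts from a list of $n$ single sites. Each unordered pair $A,B$ in the list is replaced by $A\oplus B$ at rate
\begin{equation}\label{eq:rate}
\bigl(w(|A|)+w(|B|)\bigr)\,\kappa(K(A,B)).
\end{equation}
After $n-1$ collisions a single cluster $\Acal_n$ of mass $n$ remains. Formula \eqref{eq:rate} is Smoluchowski's collision rate for two clusters diffusing in a very large box. In the plane this rate does not depend on the shapes, to leading order. The model bears the same relation to DLCA at positive density as DLA does to MDLA.

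\subsection{Main results}

Our first theorem shows that the clusters are not full-dimensional.

\begin{theorem}\label{thm:main}
Let $d\in\{2,3\}$. There are $\delta>0$ and $C<\infty$ such that, for every mobility $w$ and every $n$,
\[
\Pp\bigl(\diam\Acal_n\le n^{1/d+\delta}\bigr)\le Cn^{-\delta}.
\]
\end{theorem}

Our second theorem gives an explicit exponent in the plane.

\begin{theorem}\label{thm:explicit}
If $d=2$ and $w$ is constant, then $\Pp(\diam\Acal_n\ge n^{0.59})\to1$ as $n\to\infty$.
\end{theorem}

Thus the dimension $\log n/\log\diam\Acal_n$ is less than $1.7$ with high probability.

\begin{remark}
In the hierarchical model of Botet, Jullien and Kolb \cite{BJK}, a cluster of mass $2^{k+1}$ is formed by applying $\oplus$ to two independent clusters of mass $2^k$. The same proofs give both theorems for this model, with $0.63$ in place of $0.59$.
\end{remark}

\subsection{Extension to positive density}

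Meakin's original model lives on the torus $(\Z/N\Z)^2$. Each site initially carries a particle with probability $p$, independently. The clusters are the connected components of the occupied set. At rate one, each cluster is translated by a uniformly chosen unit lattice vector. Distinct clusters are not adjacent, so no overlap can occur. At time $\tau p^{-1}\log(1/p)$ one expects clusters with mass of order $\tau$.

\begin{theorem}\label{thm:density}
For every $\varepsilon>0$ there are $\delta>0$ and $\tau_0<\infty$ such that the following holds. Let $\tau_0\le\tau\le p^{-1/40}$ and $N\ge1/p$. Consider the particles whose cluster $U$ at time $\tau p^{-1}\log(1/p)$ fails to satisfy
\[
\tau^{1/2}\le|U|\le\tau^2\quad\text{and}\quad\diam U\ge|U|^{1/2+\delta}.
\]
Their expected number is at most $\varepsilon pN^2$.
\end{theorem}

\subsection{Open problems}
\begin{enumerate}
\item Prove Theorem \ref{thm:main} for $d\ge4$. What is missing is a substitute for Lemma \ref{lem:spread}.
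\item Does DLCA on $\Z^d$, $d\ge2$, create an infinite cluster in finite time at every positive density? Theorem \ref{thm:density} shows that the clusters become sparse, but it does not follow them until they fill space.
\end{enumerate}

\subsection{Related work}

Zero-density DLCA is a cluster coagulation process in the sense of Norris \cite{Norris}. Ziff, McGrady and Meakin \cite{ZMM} checked numerically that Smoluchowski kinetics describes the spatial model. Hammond and Rezakhanlou \cite{HR} derived such kinetics rigorously for Brownian particles without shape, and our corrector in Section \ref{sec:density} is in the spirit of their method. An exact fractal dimension is known for the stationary Hastings--Levitov model \cite{BPT}, whose particles are distorted by conformal maps.

The closest method is that of Dembo and Junge \cite{DJ}. They use the cancellation \eqref{eq:cancel} for one arriving particle, and gain a squared increment of a local energy on the lattice scale. We apply the cancellation to optimal charges on two whole clusters, and the gains multiply over scales. Polarizability is a classical quantity \cite{SchSz}. We also use Pommerenke's inequality for sums of continua \cite{Pom}, the pairing argument of Bramson and Griffeath \cite{BG}, and the light edges of Sleator and Tarjan \cite{ST}.

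\subsection{Sketch of the proof ideas}

\emph{A volume that does not decrease.}
Regard a cluster as a neutral conductor in a uniform field. Its polarizability is the induced dipole moment. This is at most $C\diam^d$, and it is given by a maximum over neutral charges. When two clusters collide, we keep their optimal charges. The dipole moments add, and the interaction energy has mean zero under harmonic measure.

\emph{Strict gain.}
The interaction energy is a harmonic function of the displacement. Its dipole-dipole asymptotics force it to fluctuate at contact, and concavity turns these fluctuations into a gain. This suffices in the plane. In space, two thin clusters may interact only weakly. In that case we gain by moving charge from one cluster to the other.

\emph{Many comparable collisions.}
Give each particle a weight that is multiplied by a small constant whenever its cluster is the lighter one in a collision. A supermartingale shows that the total weight decays polynomially. Hence a particle is on the lighter side at least $c\log n$ times on average. Sizes grow only polynomially in $n$, so most of these collisions are between comparable clusters.

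\subsection{Paper organization}
Section \ref{sec:prelim} collects potential theory and defines the polarizability. Section \ref{sec:collision} treats a single collision. Sections \ref{sec:main}, \ref{sec:explicit} and \ref{sec:density} prove Theorems \ref{thm:main}, \ref{thm:explicit} and \ref{thm:density}.

\section{Preliminaries}\label{sec:prelim}

The letters $c,C$ denote positive constants that may change from line to line.

\subsection{Potential theory}

The facts in this subsection can be found in \cite[Chapters 4 and 6]{LL}. Let $\Delta f(x)$ be the average of $f(y)-f(x)$ over the neighbors $y$ of $x$. Let $G$ be the Green function if $d=3$, and minus the potential kernel if $d=2$. Then $-\Delta G=\delta_0$ and
\begin{equation}\label{eq:green}
G(x)=g(x)+O(|x|^{-d}),\qquad \nabla^2g(x)=c_d|x|^{-d}\bigl(d\,\hat x\otimes\hat x-\mathrm{Id}\bigr).
\end{equation}
Here $g$ is the continuous Newtonian or logarithmic kernel, $c_d>0$ and $\hat x=x/|x|$.

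A \emph{charge} is a finitely supported real function on $\Z^d$. It is \emph{neutral} if its sum is zero. Write $G\mu=G*\mu$, $\mu^v=\mu(\cdot-v)$, and
\[
\langle\mu,\nu\rangle=\sum_{x,y}\mu(x)\nu(y)G(x-y),\qquad\Ecal(\mu)=\langle\mu,\mu\rangle.
\]
If $\mu$ is neutral or $d=3$, then $2d\,\Ecal(\mu)$ is the sum over edges of the squared increments of $G\mu$. So $\Ecal$ is positive definite on these charges.

The function $G\omega_K$ is constant on $K$, and equals $1/\capa(K)$ there if $d=3$. Let $\mu$ and $\nu$ be charges on clusters $A$ and $B$, let $K=K(A,B)$, and let $v$ have law $\omega_K$. Since $A-B\subset K$,
\begin{equation}\label{eq:cancel}
\Ee\langle\mu,\nu^v\rangle=0\ \text{ if $\mu$ or $\nu$ is neutral},\qquad
\Ee\langle\mu,\nu^v\rangle=\frac{\mu(A)\nu(B)}{\capa(K)}\ \text{ if }d=3.
\end{equation}

Let $T_K$ be the hitting time of a finite set $K$ by a simple random walk $(\mathsf S_j)$. If $K\subset\Bb(0,R)$, $R\ge1$ and $|x|\ge4R$, then
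\begin{equation}\label{eq:harnack}
\Pp_x(T_K<\infty,\ \mathsf S_{T_K}=v)\le C\kappa(K)|x|^{2-d}\omega_K(v);
\end{equation}
see \cite[Propositions 6.5.1, 6.5.4 and 6.6.1]{LL}.

Now let $d=3$. Capacity is increasing, $\capa(A)\le C(1+\diam A)$, and $\Pp_x(T_A<\infty)=\capa(A)\,G\omega_A(x)$. Every charge $\mu$ on $A$ satisfies $\mu(A)^2\le\capa(A)\Ecal(\mu)$. Also,
\begin{equation}\label{eq:capbounds}
\omega_K(F)\le\frac{\capa(K\cap F)}{\capa(K)},\qquad
\frac{|F|}{\max_FG\one_F}\le\capa(F)\le\frac{|F|}{\min_FG\one_F}.
\end{equation}
Finally,
\begin{equation}\label{eq:union}
\capa(A\cup B)\le\capa(A)+\capa(B)-\capa(A)\capa(B)\langle\omega_A,\omega_B\rangle.
\end{equation}
To see this, start the walk at $x$ and use inclusion-exclusion. The probability of hitting both sets is at least that of hitting $B$ at or after time $T_A$. Divide by $G(x)$ and let $|x|\to\infty$.

\subsection{Polarizability}

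For a cluster $A$ and a unit vector $e\in\mathbb R^d$, define
\begin{equation}\label{eq:alpha}
\alpha_e(A)=\max\Bigl\{2\sum_xq(x)\,e\cdot x-\Ecal(q):\ q\text{ a neutral charge on }A\Bigr\}.
\end{equation}
The maximizer $q_{A,e}$ is characterized by the fact that $Gq_{A,e}(x)-e\cdot x$ is constant on $A$. Let $c_A$ be the mean of $\omega_A$. Since $\langle q_{A,e},\omega_A\rangle=0$,
\begin{equation}\label{eq:EL}
Gq_{A,e}(x)=e\cdot(x-c_A)\ \text{ on }A,\qquad
\sum_xq_{A,e}(x)\,e\cdot x=\Ecal(q_{A,e})=\alpha_e(A).
\end{equation}
In particular, $\alpha_e(A)$ is a nonnegative quadratic form in $e$. Its trace $\alpha(A)$ is the \emph{polarizability} of $A$. It vanishes for a single site, so we work with
\[
V(A)=|A|+\alpha(A).
\]
The function $V$ is translation invariant and increasing under inclusion.

\begin{lemma}\label{lem:alpha}
Let $A$ be a cluster of diameter $R\ge1$.
\begin{enumerate}
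\item $\alpha(A)\ge(|A|-1)/(2d)$. If $d=2$, then also $\alpha(A)\ge cR^2$.
\item $|Gq_{A,e}(x)|\le R\,\Pp_x(T_A<\infty)$ for every $x$.
\item $\sum_x|q_{A,e}(x)|\le CR\kappa(A)$.
\end{enumerate}
Consequently, $V(A)\le C\alpha(A)\le CR^2\kappa(A)\le CR^d$.
\end{lemma}

\begin{proof}
(1) Let $A$ contain $N_k$ edges $\{x,x+e_k\}$, and let $q$ be the sum of $\delta_{x+e_k}-\delta_x$ over them. Then $\sum_xq(x)\,e_k\cdot x=N_k$. The energy $\Ecal(q)$ is the sum of the increments of $Gq$ along these edges, so $\Ecal(q)\le(2dN_k\Ecal(q))^{1/2}$. Testing \eqref{eq:alpha} with $q/(2d)$ gives $\alpha_{e_k}(A)\ge N_k/(2d)$. By connectedness, $\sum_kN_k\ge|A|-1$.

If $d=2$, we may assume that $A$ contains sites $x_0,\ldots,x_L$ with $x_j\cdot e_1=j$ and $L\ge R/2$. Let $\mu$ and $\nu$ be uniform on the $x_j$ with $j\ge2L/3$ and with $j\le L/3$. We have $G(x)=-\frac2\pi\log(1+|x|)+O(1)$ and $|j-k|\le|x_j-x_k|\le R$. Hence each of $\Ecal(\mu)$, $\Ecal(\nu)$ and $\langle\mu,\nu\rangle$ equals $-\frac2\pi\log R+O(1)$, and $\Ecal(\mu-\nu)\le C$. Testing with a small multiple of $R(\mu-\nu)$ gives $\alpha_{e_1}(A)\ge cR^2$.

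(2) The function $Gq_{A,e}$ is harmonic off $A$, tends to zero at infinity, and is bounded by $R$ on $A$. Apply optional stopping.

(3) Assume $0\in A$, and put $u(x)=e\cdot(x-c_A)-Gq_{A,e}(x)$. Let $\varphi(x)$ be the probability that the walk from $x$ leaves $\Bb(0,3R)$ before $T_A$. Both functions vanish on $A$ and are harmonic on $\Bb(0,3R)\setminus A$. By (2) and the maximum principle, $|u|\le CR\varphi$ in this ball. Therefore $|q_{A,e}|=|\Delta u|\le CR\,\Delta\varphi$ on $A$. The sum of $\Delta\varphi$ over $A$ is the effective conductance from $A$ to the complement of the ball, which is at most $C\kappa(A)$.

The last assertion follows from (1), (3) and \eqref{eq:EL}.
\end{proof}

\section{A single collision}\label{sec:collision}

Call two clusters \emph{$\Lambda$-balanced} if, for each of the four functions
\begin{equation}\label{eq:four}
|\cdot|,\qquad1+\diam,\qquad V,\qquad\kappa,
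\end{equation}
their values differ by a factor of at most $\Lambda$. The aim of this section is the following estimate.

\begin{lemma}[Collision inequality]\label{lem:collision}
For all clusters $A$ and $B$,
\begin{equation}\label{eq:collision}
\Ee\bigl[V(A\oplus B)^{-1/2}\bigr]\le\bigl(V(A)+V(B)\bigr)^{-1/2}.
\end{equation}
For every $\Lambda\ge1$ there are $\eta>0$ and $m_0<\infty$ with the following property. If $A,B$ are $\Lambda$-balanced and both have mass at least $m_0$, then \eqref{eq:collision} holds with the right side multiplied by $e^{-3\eta/2}$.
\end{lemma}

Throughout the section, $K=K(A,B)$, $v$ has law $\omega_K$, and $R=\diam A+\diam B$. Constants may depend on $\Lambda$. For $x\in\Z^d$, put
\[
I_e(x)=\langle q_{A,e},q_{B,e}^x\rangle.
\]
By \eqref{eq:cancel}, $\Ee I_e(v)=0$.

\subsection{Fluctuations of the interaction}

\begin{lemma}\label{lem:farfield}
Let $A,B$ be $\Lambda$-balanced, and suppose that $\alpha_e(A),\alpha_e(B)\ge\beta R^2\kappa(A)$ for some $\beta>0$. If $R$ is sufficiently large, then
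\[
\Ee|I_e(v)|\ge c\,R^2\kappa(A)^2/\kappa(K).
\]
The constant and the threshold for $R$ depend only on $\beta$ and $\Lambda$.
\end{lemma}

\begin{proof}
Translate each cluster so that it contains $0$. Put $P_A=\sum_aq_{A,e}(a)\,a$, and define $P_B$ in the same way. By \eqref{eq:EL}, $|P_A|,|P_B|\ge\beta R^2\kappa(A)$. For $a\in A$, $b\in B$ and $|x|\ge8R$, \eqref{eq:green} gives
\[
G(x+b-a)-G(x+b)-G(x-a)+G(x)=-a\cdot\nabla^2g(x)b+O\bigl(R^3|x|^{-d-1}+|x|^{-d}\bigr).
\]
Sum against $q_{A,e}(a)q_{B,e}(b)$. Neutrality and Lemma \ref{lem:alpha}(3) yield
\[
I_e(x)=-P_A\cdot\nabla^2g(x)P_B+O\Bigl(R^4\kappa(A)^2|x|^{-d}\bigl(R/|x|+R^{-2}\bigr)\Bigr).
\]

Choose the sign so that the angle $\vartheta$ between $P_A$ and $\pm P_B$ is at most $\pi/2$. Let $u$ be the unit vector bisecting this angle. Since $d\cos^2(\vartheta/2)-\cos\vartheta\ge1$,
\[
|P_A\cdot(d\,u\otimes u-\mathrm{Id})P_B|\ge|P_A||P_B|.
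\]
Take a lattice point $x$ nearest to $LRu$, with $L$ a large constant. For large $R$ we obtain $|I_e(x)|\ge cR^{4-d}\kappa(A)^2$.

The function $I_e$ is harmonic off $K$ and tends to zero at infinity. Optional stopping and \eqref{eq:harnack} give $|I_e(x)|\le C\kappa(K)R^{2-d}\,\Ee|I_e(v)|$. Comparing the two bounds proves the lemma.
\end{proof}

\subsection{Spread of the contact position}

In dimension three we also need that $v$ is not concentrated near one point.

\begin{lemma}\label{lem:spread}
Let $d=3$, and let $A,B$ be $\Lambda$-balanced with mass at least two. For all $z\in\mathbb R^3$ and $1/R\le\epsilon\le1$,
\[
\omega_K\bigl(\Bb(z,\epsilon R)\bigr)\le C\epsilon\log(2/\epsilon).
\]
\end{lemma}

\begin{proof}
Choose $u\in A-A$ and $u'\in B-B$ maximizing $|u\times u'|$, and put $W=1+|u\times u'|/R$. Let $u_A$ and $u_B$ be vectors realizing the diameters of $A$ and $B$. Both have length at least $cR$. By maximality, $B$ lies within $CW$ of a line parallel to $u_A$, and $A$ lies within $CW$ of a line parallel to $u_B$. The angle between these lines is at most $CW/R$. Hence $K$ lies in a cylinder of radius $CW$.

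Put $\phi(l)=l/\log(2+l/W)$. We claim that
\begin{equation}\label{eq:cylinder}
\capa\bigl(K\cap\Bb(z,l)\bigr)\le C\phi(l)\ \text{ for }l\ge1,\qquad\capa(K)\ge c\phi(R).
\end{equation}
The lemma then follows from \eqref{eq:capbounds}, because $\phi(\epsilon R)/\phi(R)\le C\epsilon\log(2/\epsilon)$.

For $l\le W$, the first bound follows from the capacity of a ball. For $l>W$, let $F$ be the set of lattice points of a cylinder of radius $CW$ and length $Cl$ containing $K\cap\Bb(z,l)$. Then $|F|\le ClW^2$, and $G\one_F\ge cW^2\log(2+l/W)$ on $F$. Now apply \eqref{eq:capbounds}.

For the second bound we find $F\subset K$ such that
\begin{equation}\label{eq:ribbon}
|F|\ge cRW,\qquad|F\cap\Bb(x,l)|\le Cl\min\{l,W\}\ \text{ for all }x\text{ and }l\ge1.
\end{equation}
Summing over dyadic $l$ then gives $G\one_F\le CW\log(2+R/W)$ on $F$, and \eqref{eq:capbounds} completes the proof of \eqref{eq:cylinder}.

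If $W<2$, take $F=K$. Otherwise let $\pi$ be the orthogonal projection onto the plane spanned by $u$ and $u'$. Project piecewise linear lattice paths in $A$ and $B$ to get curves $\gamma,\gamma'$ on $[0,1]$ with displacements $u,u'$. Extend them to $\mathbb R$ by $\gamma(s+1)=\gamma(s)+u$ and $\gamma'(s+1)=\gamma'(s)+u'$. The continuous map $(s,s')\mapsto\gamma(s)-\gamma'(s')$ stays within bounded distance of an invertible linear map, so it is onto the plane. Thus the translates of its image of $[0,1]^2$ by $\Z u+\Z u'$ cover the plane. This image therefore has area at least $|u\times u'|\ge RW/2$, and it lies within distance $1$ of $\pi(K)$.

Let $F\subset K$ be a maximal set whose projections are at mutual distance at least $1$. Then $|F|\ge cRW$. The projection of $K\cap\Bb(x,l)$ lies in a disk of radius $l$ and in a strip of width $CW$. This gives the second part of \eqref{eq:ribbon}.
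\end{proof}

\subsection{The collision inequality}

\begin{proof}[Proof of Lemma \ref{lem:collision}]
Write $U=A\cup(B+v)$ and $S=V(A)+V(B)$. Let $e$ run over an orthonormal basis, and put
\[
V_e=|\cdot|/d+\alpha_e,\qquad S_e=V_e(A)+V_e(B),\qquad\xi_e=2I_e(v)/S_e,\qquad\Gamma_e=V_e(U)/S_e.
\]
Let $q=q_{A,e}+q_{B,e}^v$. Then $S_e(1+\xi_e)=|U|/d+\Ecal(q)>0$. Test \eqref{eq:alpha} with $tq$ and use $1\ge2t-t^2$ for the mass term. This gives $V_e(U)\ge2tS_e-t^2S_e(1+\xi_e)$ for every $t$, so $\Gamma_e\ge(1+\xi_e)^{-1}$. Therefore
\begin{equation}\label{eq:deficit}
D_e:=1+\tfrac12\xi_e-\Gamma_e^{-1/2}\ge\tfrac12\bigl(\sqrt{1+\xi_e}-1\bigr)^2\ge0.
\end{equation}
Since $x^{-1/2}$ is convex and $\Ee\xi_e=0$,
\begin{equation}\label{eq:jensen}
\Ee\bigl[(V(U)/S)^{-1/2}\bigr]\le\sum_e\frac{S_e}S\,\Ee\Gamma_e^{-1/2}=1-\sum_e\frac{S_e}S\,\Ee D_e.
\end{equation}
This proves \eqref{eq:collision}.

Suppose that the second assertion fails for some $\Lambda$. Then there is a sequence of $\Lambda$-balanced pairs, with masses tending to infinity, along which the left side of \eqref{eq:jensen} tends to $1$. For each pair, take unit top eigenvectors of the forms $\alpha_e(A)$ and $\alpha_e(B)$. Choose the basis so that each of its vectors has inner product at least $c$ in absolute value with both of them. A uniformly random basis has this property with positive probability. By Lemma \ref{lem:alpha}, the numbers $\alpha_e(A)$, $\alpha_e(B)$, $S_e$ and $S$ are then all comparable to $\alpha(A)$.

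It follows that $\Ee D_e\to0$ for each $e$. By \eqref{eq:deficit}, $\xi_e\to0$ in probability. Since $\xi_e>-1$ has mean zero,
\begin{equation}\label{eq:nogain}
\Ee|\xi_e|\to0,\qquad\Gamma_e\to1\ \text{ in probability}.
\end{equation}
The ratio $\sigma=\alpha(A)/(R^2\kappa(A))$ is bounded, and we may assume that it converges. If the limit is positive, Lemma \ref{lem:farfield} gives $\Ee|\xi_e|\ge c\kappa(A)/\kappa(K)$. Hence
\begin{equation}\label{eq:dichotomy}
\sigma\to0\qquad\text{or}\qquad\kappa(A)/\kappa(K)\to0.
\end{equation}
For $d=2$ both alternatives are impossible, by Lemma \ref{lem:alpha}(1) and $\kappa\equiv1$.

Let $d=3$. The charge $\nu=\omega_B^v-\omega_A$ is neutral, lives on $U$, and has $\Ecal(\nu)\le C/\kappa(A)$. Test \eqref{eq:alpha} with $q+t\nu$ and optimize over $t$. We obtain
\[
V_e(U)\ge S_e(1-\xi_e)+\frac{Z_e^2}{\Ecal(\nu)},\qquad Z_e=e\cdot(v+c_B-c_A)-\langle\nu,q\rangle.
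\]
Since $S_e\le CR^2\kappa(A)$, \eqref{eq:nogain} shows that $Z_e/R\to0$ in probability.

Next, $\langle\nu,q\rangle=\langle\omega_B^v,q_{A,e}\rangle-\langle\omega_A,q_{B,e}^v\rangle$. By Cauchy--Schwarz, each term is at most $CR\sqrt\sigma$ in absolute value. By Lemma \ref{lem:alpha}(2), each is also at most $CR\kappa(A)\langle\omega_A,\omega_B^v\rangle$ in absolute value. This last bound has mean $CR\kappa(A)/\kappa(K)$ by \eqref{eq:cancel}. So $\langle\nu,q\rangle/R\to0$ in probability in both cases of \eqref{eq:dichotomy}.

We conclude that $(v+c_B-c_A)/R\to0$ in probability. This contradicts Lemma \ref{lem:spread}.
\end{proof}

\section{Growth of the diameter}\label{sec:main}

\subsection{Accumulating the gains}

Consider a cluster $U$ built from single labelled particles by binary collisions. Order clusters by mass, breaking ties by their smallest label, and write $B\prec A$ if $B$ comes first. We then call $B$ the \emph{lighter} cluster. Let $\ell(i)$ be the number of collisions in which particle $i$ belongs to the lighter cluster. Thus
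\[
\ell(U):=\sum_{i\in U}\ell(i)=\sum_{\text{collisions }(A,B)}\min\{|A|,|B|\}.
\]

Fix $\theta>0$ and put $\Lambda=e^{100/\theta}$. Take $\eta$ and $m_0$ from Lemma \ref{lem:collision}, and decrease $\eta$ so that $e^\eta\le1+1/\Lambda$. Call a collision \emph{good} if its clusters are $\Lambda$-balanced and have mass at least $m_0$. Give single particles the weight $y=1$. The result of a collision between $A$ and $B$ has weight $e^\eta(y(A)+y(B))$ if the collision is good, and $y(A)+y(B)$ otherwise. Induction gives $y(U)\le|U|^2$. Put
\[
\Phi(U)=y(U)^{3/2}V(U)^{-1/2}.
\]
The function $y^{3/2}V^{-1/2}$ is convex and homogeneous of degree one, hence subadditive. Lemma \ref{lem:collision} therefore gives
\begin{equation}\label{eq:phi}
\Ee\,\Phi(A\oplus B)\le\Phi(A)+\Phi(B).
\end{equation}

\begin{lemma}\label{lem:weights}
Put $\delta_\theta=\eta\theta/2$. Suppose that $m=|U|$ is sufficiently large in terms of $\theta$, that $\ell(U)\ge\theta m\log m$, and that $\Phi(U)\le m^{1+\delta_\theta}$. Then $(\diam U)^d\ge c\,m^{1+\delta_\theta}$.
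\end{lemma}

\begin{proof}
Follow the cluster of one particle. Each function in \eqref{eq:four} is nondecreasing along the way, and grows by a total factor of at most $Cm^3$. In an unbalanced collision, one of these functions is multiplied by more than $\Lambda$ for all particles on one side. The contribution of unbalanced collisions to $\ell(U)$ is thus at most $4m\log(Cm^3)/\log\Lambda$. Collisions with a mass below $m_0$ contribute at most $m_0m$. For large $m$, good collisions therefore contribute at least $\frac\theta2m\log m$.

Let $k(i)$ count the good collisions involving particle $i$. Then $\sum_ik(i)\ge\frac\theta2m\log m$, and Jensen's inequality gives
\[
y(U)=\sum_ie^{\eta k(i)}\ge m^{1+\delta_\theta}.
\]
Hence $V(U)=y(U)^3/\Phi(U)^2\ge m^{1+\delta_\theta}$. Apply Lemma \ref{lem:alpha}.
\end{proof}

\subsection{Counting collisions on the lighter side}

\begin{lemma}\label{lem:light}
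For every mobility, with probability at least $1-Cn^{-1/8}$,
\[
\kappa(\Acal_n)>n^{1/2}\qquad\text{or}\qquad\ell(\Acal_n)\ge\tfrac1{100}\,n\log n.
\]
\end{lemma}

\begin{proof}
Put $\epsilon=1/128$. At each time, give particle $i$ the charge $\epsilon^{\ell(i)}$, where $\ell(i)$ counts the collisions so far. Let $\mu_A$ be the resulting charge on a cluster $A$, and let $z_A$ be its sum. Put $Q_A=z_A^2$ if $d=2$ and $Q_A=\Ecal(\mu_A)$ if $d=3$. Write $\kappa_A=\kappa(A)$ and $w_A=w(|A|)$. Summing over the current clusters, define
\[
X=\sum_A\kappa_A,\qquad Y=\sum_Az_A,\qquad Q=\sum_AQ_A,\qquad M=Q\sqrt{XY}.
\]
Since $z_A^2\le\kappa_AQ_A$, Cauchy--Schwarz gives $Y^2\le XQ$. Let $T$ be the first time at which $\kappa_A>X/4$ for some $A$. We claim that $M$, stopped at $T$, is a supermartingale.

Consider a pair $B\prec A$ with contact set $K$. Its collision rate lies between $w_B\kappa(K)$ and $2w_B\kappa(K)$, and $\kappa(K)\ge\kappa_A$. The new cluster carries the charge $\mu_A+\epsilon\mu_B^v$. By \eqref{eq:cancel} and \eqref{eq:union}, or directly if $d=2$, the collision has the following effects.
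\begin{itemize}
\item The increase of $Q$ is bounded by a nonnegative variable of mean $2\epsilon z_Az_B/\kappa(K)$.
\item $X$ decreases by a nonnegative amount of mean at least $\kappa_A\kappa_B/\kappa(K)$.
\item $Y$ decreases by at least $z_B/2$.
\end{itemize}
For $a\ge0$ and $x,x'\in[0,1]$ we have $(1+a)\sqrt{(1-x)(1-x')}\le1+a-(x+x')/2$. The drift of $M$, divided by $M$, is therefore at most
\begin{equation}\label{eq:drift}
\sum_{B\prec A}w_B\frac{4\epsilon z_Az_B}Q-\sum_{B\prec A}w_B\frac{\kappa_A\kappa_B}{2X}-\sum_{B\prec A}w_B\frac{\kappa_Az_B}{4Y}.
\end{equation}

Let $B_*$ be the first cluster in the order for which $\sum_{B\preceq B_*}\kappa_B\ge X/2$. Use $Y^2\le XQ$ and the monotonicity of $w$. The first sum in \eqref{eq:drift} is at most
\[
\frac X{32Y}\sum_Bw_Bz_B\le\frac X{32Y}\sum_{B\prec B_*}w_Bz_B+\frac{w_{B_*}X}{32}.
\]
Before $T$, the products $\kappa_A\kappa_B$ with $B\prec A\preceq B_*$ add up to at least $\frac12\cdot\frac X2\cdot\frac X4$. So the second sum in \eqref{eq:drift} is at least $w_{B_*}X/32$. If $B\prec B_*$, then $\sum_{A\succ B}\kappa_A\ge X/2$. So the third sum is at least $\frac X{8Y}\sum_{B\prec B_*}w_Bz_B$. This proves the claim.

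Initially $M\le Cn^2$. Thus $M_T\le n^{17/8}$ with probability at least $1-Cn^{-1/8}$. Suppose that this holds and that $\kappa(\Acal_n)\le n^{1/2}$. Then $X_T\le4n^{1/2}$, and $M\ge Y^{5/2}X^{-1/2}$ gives $Y_T\le Cn^{19/20}$. Since $Y$ is nonincreasing, Jensen's inequality yields
\[
\epsilon^{\ell(\Acal_n)/n}\le Y_T/n\le Cn^{-1/20}.
\]
As $20\log128<100$, the lemma follows for large $n$. Small $n$ are covered by increasing $C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $\theta=1/100$. By \eqref{eq:phi}, the sum of $\Phi$ over the current clusters is a supermartingale started from $n$. Hence $\Phi(\Acal_n)\le n^{1+\delta_\theta}$ with probability at least $1-n^{-\delta_\theta}$. Suppose that this bound and the conclusion of Lemma \ref{lem:light} both hold, and that $n$ is large. If $\kappa(\Acal_n)>n^{1/2}$, then $d=3$ and $\diam\Acal_n\ge cn^{1/2}$. Otherwise Lemma \ref{lem:weights} gives $(\diam\Acal_n)^d\ge cn^{1+\delta_\theta}$. Any positive $\delta<\min\{\delta_\theta/d,1/8\}$ has the required property.
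\end{proof}

\section{An explicit exponent in the plane}\label{sec:explicit}

In the continuum, the optimal charges of Section \ref{sec:collision} can be written down by conformal mapping. For a nondegenerate continuum $A\subset\mathbb C$, let $r(A)$ be its logarithmic capacity. It is comparable to $\diam A$; see \cite{Ransford} for background. Pommerenke \cite{Pom} proved that any two continua satisfy
\begin{equation}\label{eq:pommerenke}
r(A+B)\ge r(A)+r(B).
\end{equation}

\begin{lemma}\label{lem:continuum}
Let $A,B$ be continua with capacities $r\ge s\ge r/100>0$. Let $v$ be distributed by the harmonic measure of $A-B$ from infinity. Then
\[
\Ee\log r\bigl(A\cup(B+v)\bigr)^2\ge\log\bigl(r^2+1.439\,s^2\bigr).
\]
\end{lemma}

\begin{proof}
For complex measures of finite energy, put
\[
\langle\mu,\nu\rangle=-\iint\log|z-z'|\,d\mu(z)\,d\bar\nu(z'),\qquad P(\mu)=\int\bar z\,d\mu(z).
\]
This form is positive semidefinite on neutral measures. Let $f_A(\zeta)=r\zeta+c_A+O(1/\zeta)$ map $\{|\zeta|>1\}$ conformally onto the unbounded component of $\mathbb C\setminus A$. Let $\Theta$ be uniform on the unit circle. For every $z\in A$,
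\begin{equation}\label{eq:fourier}
\Ee\log|f_A(\Theta)-z|=\log r,\qquad\Ee\bigl[\Theta\log|f_A(\Theta)-z|\bigr]=\frac{c_A-z}{2r}.
\end{equation}
The first identity says that the equilibrium potential is constant on a continuum. It shows that the bounded function $(f_A(\zeta)-z)/\zeta$ is outer. The second identity then follows from the coefficient of $1/\zeta$ in its logarithm.

Let $\omega_A$ be the law of $f_A(\Theta)$, and define $q_A$ by $\int\varphi\,dq_A=2r\,\Ee[\Theta\varphi(f_A(\Theta))]$. Then $q_A$ is neutral and $P(q_A)=2r^2$. By \eqref{eq:fourier}, $\langle\mu,q_A\rangle=P(\mu)$ for every neutral $\mu$ on $A$. Cauchy--Schwarz gives, for every continuum $A$ and such $\mu$,
\begin{equation}\label{eq:dipole}
|P(\mu)|^2\le2\,r(A)^2\langle\mu,\mu\rangle.
\end{equation}

Let $K=A-B$ and $v=f_K(\Theta)$. Put $R=r(K)$, $S=r^2+s^2$ and $L=\log(R^2/(rs))$. For $t\ge0$, apply \eqref{eq:dipole} on the continuum $A\cup(B+v)$ to
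\[
\mu=q_A+q_B^v+t\Theta(\omega_B^v-\omega_A).
\]
We have $\overline{P(\mu)}=2S+t(f_K(\Theta)+c_B-c_A)/\Theta$. This is the boundary value of a bounded holomorphic function that equals $2S+tR$ at infinity. Hence $\Ee\log|P(\mu)|\ge\log(2S+tR)$.

To compute the energy, apply \eqref{eq:fourier} to $K$ at the points $z=a-b$. This gives
\[
\Ee\langle q_A,q_B^v\rangle=0,\quad
\Ee\langle\omega_A,\omega_B^v\rangle=-\log R,\quad
\Ee\bigl[\bar\Theta\langle q_A,\omega_B^v\rangle\bigr]=\frac{r^2}R,\quad
\Ee\bigl[\bar\Theta\langle q_B^v,\omega_A\rangle\bigr]=-\frac{s^2}R.
\]
Also $\langle q_A,\omega_A\rangle=0$ and $\langle\omega_A,\omega_A\rangle=-\log r$, and similarly for $B$. Thus $\Ee\langle\mu,\mu\rangle=2S+2tS/R+t^2L$. By Jensen's inequality,
\[
\exp\Bigl(\Ee\log r\bigl(A\cup(B+v)\bigr)^2\Bigr)\ge\max_{t\ge0}\frac{(2S+tR)^2}{2(2S+2tS/R+t^2L)}=S+\frac{(R-S/R)^2}{2L-S/R^2}.
\]

By \eqref{eq:pommerenke}, $R\ge r+s$. In this range $L>1$ and $x:=S/R^2<1$. The logarithmic derivative of the last fraction with respect to $\log R$ is
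\[
\frac{2+2x}{1-x}-\frac{4+2x}{2L-x}\ge\frac{2+2x}{1-x}-\frac{2+x}{1-x}\ge0.
\]
The fraction is therefore smallest at $R=r+s$, where it equals $4s^2/\psi(s/r)$ with
\[
\psi(b)=2(1+b)^2\log\frac{(1+b)^2}b-1-b^2.
\]
The function $\psi$ is convex, since $\psi''(b)=4\log\frac{(1+b)^2}b+2+2(1-1/b)^2$. Moreover, $\psi(1/100)<8.5$ and $\psi(1)=8\log4-2<9.1$. Finally, $4/9.1>0.439$.
\end{proof}

For a lattice cluster $A$, let $r(A)$ be the capacity of the union of the closed unit squares centered at its sites. Let $h(u)=-u\log u-(1-u)\log(1-u)$, and put
\[
\Gamma(u)=\bigl(h(u)+u\log\tfrac{23}{16}\bigr)\one_{\{u\ge10^{-3}\}},\qquad0\le u\le\tfrac12.
\]

\begin{lemma}\label{lem:lattice}
Let $A,B\subset\Z^2$ be clusters of masses $(1-u)m$ and $um$, where $u\le1/2$. Put
\[
J=\log r(A\oplus B)^2-(1-u)\log r(A)^2-u\log r(B)^2.
\]
Then $J\ge0$ and $|J-\Ee J|\le C$. If $m$ is sufficiently large, then $\Ee J\ge\Gamma(u)$.
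\end{lemma}

\begin{proof}
Let $r\ge s$ be the two capacities. The first two claims follow from $r\le r(A\oplus B)\le Cr$. For the last claim we may assume $u\ge10^{-3}$. If $s<r/100$, then $J\ge u\log10^4\ge\Gamma(u)$, because $h(u)\le u(1+\log10^3)$.

If $s\ge r/100$, we claim that for large $m$,
\begin{equation}\label{eq:latticegain}
\Ee\log r(A\oplus B)^2\ge\log\bigl(r^2+\tfrac{23}{16}s^2\bigr).
\end{equation}
The weighted inequality of arithmetic and geometric means then gives $\Ee J\ge\Gamma(u)$, whichever of the two clusters has capacity $s$.

Suppose that \eqref{eq:latticegain} fails along a sequence with $m\to\infty$. Translate the clusters to contain $0$ and rescale by $1/r$. Along a subsequence they converge in Hausdorff distance to nondegenerate continua $A_\infty$ and $B_\infty$. The contact sets are connected and converge to $A_\infty-B_\infty$. Their harmonic measures converge weakly, by the invariance principle and the Beurling estimate \cite[Section 6.8]{LL}. Capacity is continuous under Hausdorff convergence of continua, by Carath\'eodory's kernel theorem. In the limit we contradict Lemma \ref{lem:continuum}, since $23/16<1.439$.
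\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:explicit}]
All pairs collide at the same rate, so the collisions form Kingman's coalescent tree. Seen from the root, a node of mass $m$ splits into masses $k$ and $m-k$, with $k$ uniform on $\{1,\ldots,m-1\}$. The two subtrees are then independent and of the same kind \cite{Aldous}. Given the tree, the clusters are built from the leaves by applying $\oplus$.

At each internal node define $m$, $u$ and $J$ as in Lemma \ref{lem:lattice}. Telescoping gives
\[
\log\frac{r(\Acal_n)^2}{r(\{0\})^2}=\sum_{\text{nodes}}\frac mnJ,\qquad\log n=\sum_{\text{nodes}}\frac mnh(u).
\]
The mean $a_n$ of $\sum_{\text{nodes}}m^2$ satisfies $a_n=n^2+\frac2{n-1}\sum_{k<n}a_k$, so $a_n\le3n^2$ by induction. A martingale indexed by the nodes, with increments bounded by $Cm/n$, is therefore bounded in $L^2$ uniformly in $n$.

Let $\bar J$ be the conditional mean of $J$ given the two colliding clusters. Given the tree, $\sum\frac mn(J-\bar J)$ is such a martingale.

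If $u$ is uniform on $[0,1/2]$, then $\Ee h(u)=1/2$ and
\[
\Ee\Gamma(u)\ge\tfrac12+\tfrac14\log\tfrac{23}{16}-2\cdot10^{-5}>0.5907.
\]
So there is $m_1$ such that, at nodes of mass $m\ge m_1$, we have $\bar J\ge\Gamma(u)$, and $\Gamma(u)-1.181\,h(u)$ has nonnegative mean under the splitting law. Reveal the tree from the root. Then
\[
\sum_{\text{nodes with }m\ge m_1}\frac mn\bigl(\Gamma(u)-1.181\,h(u)\bigr)
\]
is bounded below by a second martingale of the above kind. The nodes with $m<m_1$ have $\sum m/n\le m_1$.

Altogether, $\log r(\Acal_n)^2\ge1.181\log n-\Xi_n$ for a random variable $\Xi_n$ with $\Ee\,\Xi_n^2\le C$. Since $\diam\Acal_n\ge c\,r(\Acal_n)$ and $1.181/2>0.59$, the theorem follows.
\end{proof}

\section{Positive density}\label{sec:density}

We now work with the torus model of Theorem \ref{thm:density}. Put
\[
\bar n=pN^2,\qquad L=\log(1/p),\qquad t=\tau L/p,\qquad M=\tau^2,\qquad\rho=\lceil p^{-1/3}\rceil.
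\]
We assume that $\tau\le p^{-1/40}$ is large, so that $p$ is small. Let $x_i(s)$ and $U_i(s)$ be the position and the cluster of particle $i$ at time $s$. Let $X(s)$ be the number of clusters.

Any $k$ given particles move as independent rate-one walks until two of them are in the same cluster. Summing over their starting points gives, for all sites $z_1,\ldots,z_k$,
\begin{equation}\label{eq:kpoint}
\Pp(z_1,\ldots,z_k\text{ belong to $k$ distinct clusters at time }s)\le p^k.
\end{equation}

\subsection{Masses and number of clusters}

\begin{lemma}\label{lem:kinetics}
For $L/p\le s\le t$,
\[
\Ee\sum_i\min\{|U_i(s)|,M\}\le C\bar n\,\frac{ps}L,\qquad\Ee X(s)\le C\bar n\,\frac L{ps}.
\]
\end{lemma}

\begin{proof}
Put $\varphi=(1-G/G(\rho e_1))_+$. This function is supported in $\Bb(0,2\rho)$ and is at least $1/2$ on $\Bb(0,M)$. It is subharmonic away from $0$, and $\sum_{x\ne0}\Delta\varphi(x)=-\Delta\varphi(0)\le C/L$. By \eqref{eq:kpoint},
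\[
\frac d{ds}\,\Ee\sum_{i,j}\varphi(x_i-x_j)=2\,\Ee\sum_{i,j:\,U_i\ne U_j}\Delta\varphi(x_i-x_j)\le C\bar np/L.
\]
Initially the mean of the double sum is at most $\bar n(1+Cp\rho^2)\le C\bar n$. By connectedness, $U_i$ has at least $\min\{|U_i|,M\}$ particles within distance $M$ of $x_i$. This proves the first bound.

For the second we follow \cite{BG}. Let $2\le l\le1/p$ be an integer, and divide the torus into at most $4N^2/l^2$ boxes of side at most $l$. Choose one particle from each cluster, and pair these particles within each box, leaving at most one unpaired. Two independent walks started in the same box meet by time $l^2$ with probability at least $c/\log l\ge c/L$. Therefore
\[
\Ee X(s+l^2)\le\Ee X(s)-\frac cL\Bigl(\Ee X(s)-\frac{4N^2}{l^2}\Bigr).
\]
Thus $\Ee X$ falls from $32N^2/l^2$ to $32N^2/(2l)^2$ within time $CLl^2$. Start with $l=\lceil p^{-1/2}\rceil$ and double $l$ repeatedly. This gives $\Ee X(s)\le CN^2L/s$.
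\end{proof}

\subsection{The collision inequality at positive density}

Call a cluster \emph{regular} if it has mass at most $M$ and was built from single particles by binary collisions. Regular clusters may be viewed as subsets of $\Z^2$. For any $\theta>0$, Section \ref{sec:main} defines $\ell$, $y$ and $\Phi$ for them.

\begin{lemma}\label{lem:regular}
At time $t$, the expected number of particles in irregular clusters is at most $C\bar n/\tau$, and
\[
\Ee\sum_{U\ \mathrm{regular}}\Phi(U)\le2\bar n.
\]
\end{lemma}

\begin{proof}
A \emph{triple event} consists of a jump and three particles $i,j,k$ with the following properties. Just before the jump they lie in distinct clusters and $|x_k-x_i|\le3\rho$, and the jump makes $i$ and $j$ adjacent. By \eqref{eq:kpoint}, the expected number of triple events up to time $t$ is at most
\begin{equation}\label{eq:triple}
CtN^2p^3\rho^2\le C\bar n\,\tau Lp^{1/3}.
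\end{equation}
An irregular cluster of mass at most $M$ contains two initially adjacent particles or the three particles of a triple event. Such clusters hold at most $CM\bar n(p+\tau Lp^{1/3})\le C\bar n/\tau$ particles on average. By Lemma \ref{lem:kinetics}, the clusters of mass above $M$ hold at most $C\bar n\tau/M$ particles on average. This proves the first assertion.

For the second, we add a corrector that replaces each actual contact position by harmonic measure. Measure the position $x_A$ of a regular cluster $A$ by its particle of smallest label. For regular $A$ and $B$, each translated to position $0$, and for $v\in K=K(A,B)$, put
\[
F(v)=\Phi\bigl(A\cup(B+v)\bigr)-\Phi(A)-\Phi(B).
\]
Then $|F|\le CM^3$. By \eqref{eq:phi}, the mean $\bar F$ of $F$ under $\omega_K$ is nonpositive.

Let $\psi$ be the bounded function on $\Z^2$ that equals $F-\bar F$ on $K$ and is harmonic elsewhere. It tends to zero at infinity. Hence $\psi=-G(\Delta\psi)$, where $\Delta\psi$ is a neutral charge on $K\subset\Bb(0,2M)$ of total variation at most $CM^5$. For $|x|\ge\rho/2$, \eqref{eq:green} gives $|\psi(x)|\le CM^6/|x|$, and the increments of $\psi$ along edges at $x$ are at most $CM^6/|x|^2$.

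Fix a smooth radial cutoff $\chi$ that equals $1$ on $\Bb(0,1)$ and vanishes outside $\Bb(0,2)$. Put $\psi_{A,B}(x)=\chi(x/\rho)\psi(x)$. Then
\begin{equation}\label{eq:corrector}
|\psi_{A,B}|\le CM^3,\qquad|\Delta\psi_{A,B}|\le CM^6\rho^{-3}\one_{\Bb(0,3\rho)}\ \text{ off }K.
\end{equation}
Summing over regular clusters and over unordered pairs of them, define
\[
\Psi=\sum_A\Phi(A)+\sum_{\{A,B\}}\psi_{A,B}(x_B-x_A).
\]

Split each jump into two stages: first the cluster moves, and then adjacent clusters merge. The first stage gives $\Psi$ the drift $2\sum\Delta\psi_{A,B}(x_B-x_A)$. By \eqref{eq:kpoint} and \eqref{eq:corrector}, its expected contribution up to time $t$ is at most
\[
CtN^2p^2M^6/\rho\le C\bar nM^6\tau Lp^{1/3}.
\]

Consider the second stage. In a binary collision of regular clusters $A$ and $B$, the terms
\[
\Phi(A)+\Phi(B)+\psi_{A,B}(v)=\Phi\bigl(A\cup(B+v)\bigr)-\bar F
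\]
are replaced by $\Phi(A\cup(B+v))$, or by $0$ if the new mass exceeds $M$. This does not increase $\Psi$. In any other collision, terms $\Phi(A)$ are only removed. Each remaining nonzero pair term that is created or removed is of one of two types. Either it involves a third cluster within distance $3\rho$ of a new contact, or it belongs to two clusters that touch in a nonbinary collision. In both cases it can be charged to a triple event, and each triple event is charged a bounded number of times. By \eqref{eq:triple}, the second stage contributes at most $C\bar nM^3\tau Lp^{1/3}$ in expectation.

At times $0$ and $t$, the pair sum in $\Psi$ has expected absolute value at most $CM^3N^2p^2\rho^2\le C\bar nM^3p^{1/3}$. The first sum initially has mean at most $\bar n$. Altogether,
\[
\Ee\sum_{U\ \mathrm{regular}}\Phi(U)\le\bar n\bigl(1+C\tau^{13}Lp^{1/3}\bigr)\le\bar n\bigl(1+CLp^{1/120}\bigr)\le2\bar n.\qedhere
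\]
\end{proof}

\subsection{Typical clusters}

\begin{proof}[Proof of Theorem \ref{thm:density}]
Fix a large $b$. Put $k=\lfloor\log\tau/\log b\rfloor$ and $s_j=b^jL/p$ for $0\le j\le k$. Consider the particles whose cluster is regular at time $t$. For $j<k$, say that such a particle \emph{misses} $j$ if it is never in the lighter cluster of a collision during $(s_j,s_{j+1}]$.

Within one cluster at time $s_{j+1}$, all particles that miss $j$ come from a single cluster at time $s_j$, and that cluster has mass at most $M$. By Cauchy--Schwarz and Lemma \ref{lem:kinetics}, the expected number of particles that miss $j$ is at most
\[
\Bigl(\Ee X(s_{j+1})\cdot\Ee\sum_i\min\{|U_i(s_j)|,M\}\Bigr)^{1/2}\le C\bar n\,b^{-1/2}.
\]
In a regular cluster with $\ell(U)<k|U|/2$, the particles miss more than $k/2$ indices on average. So the expected number of particles in such clusters is at most $2C\bar nb^{-1/2}$. Choose $b$ to make this at most $\varepsilon\bar n/2$, and put $\theta=1/(8\log b)$. If $\tau\ge b$, every other regular cluster satisfies $\ell(U)\ge\theta|U|\log|U|$, because $|U|\le\tau^2$.

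We discard three further classes of clusters, and bound the expected number of particles in each by Lemmas \ref{lem:kinetics} and \ref{lem:regular}.
\begin{itemize}
\item Irregular clusters hold at most $C\bar n/\tau$.
\item Clusters of mass below $\tau^{1/2}$ hold at most $\tau^{1/2}\Ee X(t)\le C\bar n\tau^{-1/2}$.
\item Regular clusters with $|U|\ge\tau^{1/2}$ and $\Phi(U)>|U|^{1+\delta_\theta}$ hold at most $2\bar n\tau^{-\delta_\theta/2}$.
\end{itemize}
For large $\tau_0$ these bounds add up to at most $\varepsilon\bar n/2$. Lemma \ref{lem:weights} applies to every remaining cluster, and gives the theorem with $\delta=\delta_\theta/4$.
\end{proof}

\end{document}
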